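\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\G}{\Gamma}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Uc}{\mathcal U}
\newcommand{\Vc}{\mathcal V}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Sc}{\mathcal S}
\newcommand{\Cc}{\mathcal C}
\newcommand{\bx}{\mathbf x}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}

\title[Harmonic measures of maximal dimension]{Harmonic measures of maximal dimension for hyperbolic groups}
\author{Claude}
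\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every non-elementary hyperbolic group is the fundamental group of a closed Riemannian manifold, of any prescribed finite regularity, whose harmonic measure at infinity has maximal Hausdorff dimension. In negative curvature this property is conjectured to force local symmetry. We prove, in every dimension, that the negatively curved metrics which have it depend locally on only finitely many parameters.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed Riemannian manifold whose fundamental group $\G$ is non-elementary hyperbolic. Denote by $d$, $p_t$ and $G$ the distance, the heat kernel and the Green function of the universal cover $X$. The entropy and the drift of Brownian motion are
\[
h:=\lim_{t\to\infty}-\frac1t\int_X p_t(x,y)\log p_t(x,y)\,dy,\qquad
\ell:=\lim_{t\to\infty}\frac1t\int_X p_t(x,y)\,d(x,y)\,dy .
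\]
They are positive, and together with the exponential volume growth rate $v$ they satisfy the fundamental inequality
\[
h\le \ell\, v
\]
(see \cite{Kai86}). This inequality compares two Hausdorff dimensions: $h/\ell$ for the harmonic measure on $\partial\G$, and $v$ for $\partial\G$ itself \cite{Kai90,Led90,BHM}. Tanaka \cite{Tan} has shown that, for a strongly hyperbolic metric or a word metric on $\G$, the Bowen-Margulis current is the only invariant Radon measure of maximal dimension on the boundary square, up to scale. We study the question, going back to Kaimanovich \cite{Kai90} and Ledrappier \cite{Led90}, of when Brownian motion produces the measure of maximal dimension.

The known answers point toward rigidity. For negatively curved surfaces, $h=\ell v$ holds only in constant curvature \cite{Kat,Led90,Ham}. For word metrics and finitely supported symmetric random walks, equality forces $\G$ to be virtually free \cite{GMM}. For finitely supported walks on cocompact Fuchsian groups and on many real hyperbolic lattices, the harmonic measure is singular to Lebesgue measure \cite{KT,Ben,Bog}. Our first result is that for Brownian motion, equality puts no restriction at all on the hyperbolic group.

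\begin{theorem}\label{Thm:existence}
Let $\G$ be a non-elementary hyperbolic group and let $k\ge3$ be an integer. There exists a closed manifold with fundamental group $\G$ and a Riemannian metric of class $C^k$ on it such that, on the universal cover,
\begin{equation}\label{Eq:main}
C^{-1}e^{-d(x,y)}\le G(x,y)\le Ce^{-d(x,y)}\qquad\text{whenever }d(x,y)\ge1 .
\end{equation}
For this metric $v=1$ and $h=\ell v>0$, and the harmonic measure is a Patterson-Sullivan measure.
\end{theorem}

The group may have torsion, property (T), or any boundary. One can start from any closed smooth Riemannian manifold $(M,g_0)$ of dimension at least three with fundamental group $\G$. The metric in the theorem then lives on $M\times S^N$ and has the same harmonic measure as $g_0$. The dimension $N$ grows with $k$, and the construction does not give $k=\infty$.

\subsection{A connection to rigidity in negative curvature}

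The Kaimanovich-Ledrappier conjecture asserts that a closed negatively curved manifold with $h=\ell v$ is locally symmetric. In dimension at least three it is open; see \cite{Fox} for a recent account. (A proof of Katok's conjecture, which is the parallel statement for the Liouville measure, has been announced in \cite{OAI}.) We do not settle the conjecture. We show that on every manifold, without any pinching assumption, it can fail only on a locally finite-dimensional set of metrics.

Fix a closed manifold $M$, and give the space of smooth metrics the $C^\infty$ topology. The equality $h=\ell v$ is scale invariant, so we normalize and put
\[
\Ec:=\{g \ : \ g\text{ is smooth and negatively curved},\ v=1,\ h=\ell v\}.
\]
To factor out diffeomorphisms near a metric $g_0$ we use the slice $\Sc(g_0):=\{g:\dv_{g_0}g=0\}$. There is a continuous map from a neighborhood of $g_0$ to $\Sc(g_0)$ which fixes $g_0$ and sends each metric to an isometric one \cite{Ebi}, \cite[Section 2]{GKL}.

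\begin{theorem}\label{Thm:finite}
Let $g_0$ be a smooth negatively curved metric on a closed $n$-manifold $M$. There exist a neighborhood $\Uc$ of $g_0$, finitely many smooth symmetric $2$-tensors $e_1,\dots,e_m$ and a constant $C$ such that
\[
\|g-g'\|_{H^{-n-2}}\le C\sum_{i=1}^m|\langle g-g',e_i\rangle_{L^2}|\qquad\text{for all }g,g'\in\Ec\cap\Sc(g_0)\cap\Uc .
\]
In particular, a metric in $\Ec\cap\Sc(g_0)\cap\Uc$ is determined by $m$ real numbers.
\end{theorem}

\begin{corollary}\label{Cor:finite}
The strict inequality $h<\ell v$ holds on an open dense set of negatively curved metrics on $M$. Moreover, every negatively curved metric admits an integer $m$ with the following property: it belongs to no continuous family, parametrized by $\R^{m+1}$, of pairwise non-homothetic negatively curved metrics with $h=\ell v$.
\end{corollary}

\subsection{Outline of the proofs}

Both theorems rest on the fact that distances respond to changes of the metric which Brownian motion hardly notices.

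For Theorem \ref{Thm:existence}, we embed a symbolic coding of the topological flow of $\G$ into $M\times S^N$. The fiber coordinate records a bi-infinite geodesic word, and the holonomy of a volume-preserving connection shifts the word. The orbits are made into shortest paths, with a speed read off from the Green function of $g_0$. This speed is only H\"older continuous in the word, but it extends to a $C^k$ function when $N$ is large. We then rescale the fibers so that the harmonic functions of $g_0$ remain harmonic. Several ingredients are borrowed. Making selected curves into shortest paths goes back to Hedlund \cite{Hed} (see also \cite{BB}), and to Ma\~n\'e \cite{Man} for the orbits of a flow. The rescaling is the usual one for harmonic morphisms \cite{BW}. The distance functions on the flow space are modeled on those of Mineyev \cite{Min}, with the time coordinate used in \cite{Tan}.

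For Theorem \ref{Thm:finite}, we write $h=\ell v$ as an equality between the marked length spectrum and its analogue for the Green function. The linearization of the first is the X-ray transform, whose normal operator is elliptic; here we follow Guillarmou and Lefeuvre \cite{GL} and Guillarmou, Knieper and Lefeuvre \cite{GKL}. We show that the linearization of the second is infinitely smoothing. This is at first a bound on periodic orbits only, and thermodynamic formalism turns it into a bound on the normal operator.

\subsection{Organization of the paper}

Section \ref{Sec:pre} collects estimates on Green functions. In Section \ref{Sec:existence}, we construct the metric and prove Theorem \ref{Thm:existence}. In Section \ref{Sec:variation}, we compute the variation of Green lengths. In Section \ref{Sec:finite}, we prove Theorem \ref{Thm:finite} and Corollary \ref{Cor:finite}.

\medskip
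{\bf Notation}: The letters $c,C$ stand for positive constants which may differ at each occurrence, and $f\asymp f'$ means $cf\le f'\le Cf$. We fix a finite symmetric generating set $S$ of $\G$ and write $|a,b|$ for the word distance. Geodesics in $\G$ are word geodesics.

\section{Preliminary}\label{Sec:pre}

\subsection{Admissible functions}

We say that two pairs $(a,a')$ and $(b,b')$ in $\G$ are {\it $n$-separated} if
\[
|a,b|+|a',b'|-|a,a'|-|b,b'|\ge2n .
\]
The following is strong hyperbolicity in the sense of \cite{NS}, without the triangle inequality.

\begin{definition}
A symmetric left-invariant function $D:\G\times\G\to\R$ is {\it admissible} if there are $c,C,\alpha,n_0>0$ such that:
\begin{itemize}
\item[(A1)] $D(a,b)\ge c|a,b|-C$ and $|D(a,b)-D(a,b')|\le C|b,b'|$;
\item[(A2)] $|D(a,b)-D(a,z)-D(z,b)|\le C$ if $z$ lies on a geodesic from $a$ to $b$;
\item[(A3)] $|D(a,b)-D(a',b)-D(a,b')+D(a',b')|\le Ce^{-\alpha n}$ if $(a,a')$ and $(b,b')$ are $n$-separated and $n\ge n_0$.
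\end{itemize}
\end{definition}

By (A1), property (A2) persists, with a larger constant, for $z$ within bounded distance of a geodesic.

\subsection{Green functions}

Let $g$ be a smooth metric on $M$. Since $\G$ is non-amenable, the bottom of the spectrum of $X$ is positive \cite{Bro}. Fix a smooth compactly supported probability measure $\mu$ on $X$, independent of $g$. For $a,b\in\G$, put
\[
w_a(x):=\int G(x,y)\,d(a\mu)(y),\qquad G[a,b]:=\int w_a\,d(b\mu),\qquad D_g(a,b):=-\log G[a,b].
\]
Fix $o\in X$. By the Harnack inequality $G[a,b]\asymp G(ao,bo)$ when $d(ao,bo)\ge1$. Together with interior elliptic estimates it also gives
\begin{equation}\label{Eq:gradient}
|\nabla^jw_a|\le C_jw_a\qquad(j\ge1).
\end{equation}

\begin{proposition}[Ancona \cite{Anc87,Anc90}, Anderson and Schoen \cite{AS}]\label{Prop:Ancona}
The function $D_g$ is admissible, and
\begin{equation}\label{Eq:Agmon}
\sum_{z\in\G}e^{c|a,z|}\,G[a,z]^2\le C .
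\end{equation}
If $g_0$ is negatively curved, the constants are uniform for $g$ in a small $C^3$ ball about $g_0$.
\end{proposition}

Here \eqref{Eq:Agmon} is Agmon's estimate for an operator with a spectral gap, and with the Harnack inequality it gives (A1). Property (A2) is Ancona's inequality, which holds on Gromov hyperbolic manifolds of bounded geometry with a spectral gap \cite{Anc90}. Property (A3) is the standard iteration of the boundary Harnack principle \cite[Section 6]{AS}. Indeed, separation by $n$ leaves room for $cn$ nested half-spaces, and the oscillation of $G(x,\cdot)/G(x',\cdot)$ contracts by a fixed factor from each of them to the next. In pinched negative curvature the constants in these inequalities are controlled by the dimension and the curvature bounds.

We also recall from the same references that the Martin boundary is $\partial\G$. The harmonic measures satisfy
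\begin{equation}\label{Eq:Martin}
\frac{d\nu_x}{d\nu_o}(\xi)=K_g(x,\xi):=\lim_{y\to\xi}\frac{G(x,y)}{G(o,y)} .
\end{equation}

\section{Brownian motions of maximal dimension}\label{Sec:existence}

We deduce Theorem \ref{Thm:existence} from the following statement, in which the harmonic functions and the distance are prescribed independently.

\begin{proposition}\label{Prop:independent}
Let $(M,g_0)$ be a closed smooth Riemannian manifold of dimension $n\ge3$ with fundamental group $\G$. Let $D$ be admissible and let $k\ge3$. For some $N\ge2$ there exist a $C^k$ metric $g$ and a positive $C^k$ function $f$ on $M\times S^N$ with the following properties, where $\pi:X\times S^N\to X$ is the projection.
\begin{itemize}
\item[(i)] $\Delta_g(\varphi\circ\pi)=f^{-2}(\Delta_{g_0}\varphi)\circ\pi$ for all $\varphi\in C^2(X)$, and $f^{-2}\vol_g$ is the product of $\vol_{g_0}$ with a smooth volume on $S^N$.
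\item[(ii)] For any $p\in X\times S^N$ one has $d_g(ap,bp)=D(a,b)+O(1)$ for $a,b\in\G$.
\end{itemize}
\end{proposition}

\subsection{Distance functions on the flow space}

Let $\bx=(x_i)_{i\in\Z}$ be a bi-infinite geodesic in $\G$. Its label is the word $\omega$ with $\omega_i=x_i^{-1}x_{i+1}$. The labels form a closed subset $\Sigma\subset S^\Z$, invariant under the shift $\sigma$. By (A3) the following limits exist:
\begin{align*}
\beta_\pm(z)&:=\lim_{j\to\pm\infty}\big(D(z,x_j)-D(x_0,x_j)\big),\\
\beta_0&:=\lim_{j\to\infty}\tfrac12\big(D(x_{-j},x_0)+D(x_0,x_j)-D(x_{-j},x_j)\big).
\end{align*}
Put $t_i:=\frac12(\beta_-(x_i)-\beta_+(x_i))$. By (A2),
\begin{equation}\label{Eq:time}
t_j-t_i=D(x_i,x_j)+O(1)\qquad(i\le j).
\end{equation}
Hence there is an integer $L$, independent of $\bx$, with $t_i-t_{i-L}\ge1$ for all $i$. Take a smooth compactly supported $\phi_0\ge0$ with $\sum_i\phi_0(\tau-i)=1$, and let $\phi:=L^{-1}1_{[0,L]}*\phi_0$. Define
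\[
T(\tau):=\sum_i\phi(\tau-i)\,t_i,\qquad
R(\bx,\tau):=T'(\tau)=\frac1L\sum_i\phi_0(\tau-i)(t_i-t_{i-L})\ge\frac1L,
\]
and, for $z\in\G$,
\[
u_z(\bx,\tau):=\beta_0+\max\{\beta_+(z)+T(\tau),\ \beta_-(z)-T(\tau)\}.
\]
Suppose we replace $(x_i)$ by $(x_{i+1})$ and $\tau$ by $\tau-1$. Then $\beta_\pm$ decreases by $\beta_\pm(x_1)$, the value of $T$ decreases by $t_1$, and $\beta_0$ increases by $\frac12(\beta_+(x_1)+\beta_-(x_1))$. So $R$ and $u_z$ are unchanged. Note also that $R$ depends on $\bx$ only through its label.

\begin{lemma}\label{Lem:calibration}
There exists $\alpha'>0$ such that the following hold for $|\tau|\le2$, uniformly in $z$ and $\bx$.
\begin{itemize}
\item[(i)] $u_z(\bx,\cdot)$ is Lipschitz, with $|\partial_\tau u_z|\le R$ almost everywhere.
\item[(ii)] $u_z(\bx,\tau)=D(z,x_0)+O(1)$.
\item[(iii)] If $x_i=x_i'$ for $|i|\le l$, then $|u_z(\bx,\tau)-u_z(\bx',\tau)|\le Ce^{-\alpha'l}$. The same bound holds for $R$ and for each of its $\tau$-derivatives.
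\end{itemize}
\end{lemma}

\begin{proof}
Part (i) is immediate. Let $x_j$ be a point of $\bx$ nearest to $z$, and suppose that $j\ge0$. By (A2) and the thinness of triangles,
\begin{equation}\label{Eq:beta}
\beta_-(z)=D(z,x_0)+O(1),\qquad \beta_+(z)=D(z,x_0)-2D(x_0,x_j)+O(1).
\end{equation}
For $j\le0$ the two signs are exchanged. Since $\beta_0$ and $T(\tau)$ are bounded, (ii) follows.

For (iii) we may assume that $l$ is large. By (A3), the limit defining $\beta_0$ is within $Ce^{-\alpha l}$ of its $l$-th term, which is the same for $\bx$ and $\bx'$. If $j\le l/2$ and $J\ge l$, then $(z,x_0)$ and $(x_J,x'_J)$ are $(l/2-O(1))$-separated. So the two values of $\beta_+(z)$ differ by at most $Ce^{-\alpha l/2}$. The same holds for $\beta_-(z)$ if $j\ge-l/2$. This proves the claim for $t_i$ with $i$ bounded, hence for $T$ and its derivatives. It also proves the claim for $u_z$ when $|j|\le l/2$.

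If $j>l/2$, then \eqref{Eq:beta} gives $\beta_-(z)-\beta_+(z)\ge cl-C$ for both geodesics. Both maxima are then attained by the second entry, which we have already controlled. The case $j<-l/2$ is symmetric.
\end{proof}

\subsection{Coding the flow in a sphere bundle}

Put $K:=k+2$ and $\lambda:=1/(2|S|)$, and identify $S$ with $\{0,\dots,|S|-1\}$. Choose $q\ge1$ with $\lambda^{K/q}\ge e^{-\alpha'}$, and let $N:=2q$. Define $y:\Sigma\to\R^N$ by
\[
y_j(\omega):=\sum_{i\ge0}\lambda^i\omega_{j+iq}\quad(0\le j<q),\qquad
y_j(\omega):=\sum_{i\ge0}\lambda^i\omega_{j-iq}\quad(-q\le j<0).
\]
If $\omega$ and $\omega'$ differ at an index of absolute value at most $l$, then $|y(\omega)-y(\omega')|\ge\frac12\lambda^{l/q}$. Therefore
\begin{equation}\label{Eq:flat}
e^{-\alpha'l}\le2^K|y(\omega)-y(\omega')|^K .
\end{equation}
Moreover $y(\sigma\omega)=F_{\omega_0}(y(\omega))$, where $F_s$ is the affine map given by
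\[
(F_sy)_{q-1}=\frac{y_0-s}{\lambda},\qquad (F_sy)_{-1}=s+\lambda y_{-q},\qquad (F_sy)_j=y_{j+1}\ \text{ otherwise}.
\]
Its determinant is $1$.

Join $F_s$ to the identity by a path of affine maps of determinant one, parametrized by $t\in[0,\frac12]$ and stationary near the endpoints. The generating vector fields are divergence-free, so their contractions with the volume form are exact. Cutting off the primitives, we obtain compactly supported divergence-free fields $W_{s,t}$ whose flow agrees with this path near $y(\Sigma)$. Let $Y:=S^N$, with a smooth metric $g_Y$ containing a Euclidean ball that holds all these supports.

Choose disjoint closed boxes $Q_s\cong[0,\frac12]\times B^{n-1}$ in $M$, one for each $s\in S$, and lifts $\widetilde Q_s\subset X$. Take a cutoff $\chi$ which is supported in the interior of $B^{n-1}$ and equals $1$ near $0$. We give the bundle $M\times Y\to M$ the following connection. Over $Q_s$ the horizontal lift of a vector $\xi$ is
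\[
\xi^H:=\xi+\chi\,dt(\xi)\,W_{s,t},
\]
and elsewhere $\xi^H:=\xi$. For every vector field $\xi$ on $M$,
\begin{equation}\label{Eq:div}
\dv(\xi^H)=\dv\xi,
\end{equation}
where the divergences are taken for $\vol_{g_0}\otimes\vol_{g_Y}$ and $\vol_{g_0}$.

For each pair $s,s'\in S$, choose an embedded arc from the end of the core $[0,\frac12]\times\{0\}$ of $Q_s$ to the beginning of the core of $Q_{s'}$. We parametrize it regularly by $[\frac12,1]$, and require that it continue both cores smoothly, avoid the boxes except at its ends, and lift to a path from $\widetilde Q_s$ to $s\widetilde Q_{s'}$. Such arcs exist because $n\ge3$.

Concatenating cores and arcs, every $\omega\in\Sigma$ gives a smooth immersed curve $c_\omega:\R\to M$ which runs through the core of $Q_{\omega_i}$ during $[i,i+\frac12]$. Lift it horizontally, starting from $(c_\omega(0),y(\omega))$. During $[i-\frac12,i]$ the lift has fiber coordinate $y(\sigma^i\omega)$. We call these lifts {\it leaves}. They define a continuous map
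\[
(\Sigma\times\R)\big/\big((\omega,\tau)\sim(\sigma\omega,\tau-1)\big)\longrightarrow M\times Y .
\]
This map is injective. Over a box, the base point determines $\tau\in[0,\frac12]$ and then the fiber point determines $\omega$. Elsewhere, the fiber point determines $\omega$ and then the base point determines $\tau\in(\frac12,1)$.

Let $\Lambda$ be the image, which is compact. Its preimage $\widetilde\Lambda\subset X\times Y$ consists of the pairs $(\bx,\tau)$ modulo reindexing, and the leaf of $\bx$ lies over $x_i\widetilde Q_{\omega_i}$ at time $i$. Thus $R$ is a function on $\Lambda$, and $u_z$ is a function on $\widetilde\Lambda$.

\subsection{Construction of the metric}

Fix a $C^k$ function $\rho:M\times Y\to[0,1]$ with $\rho\asymp\dist(\cdot,\Lambda)^{k+1}$; a multiple of a power of the regularized distance will do \cite[Chapter VI]{Ste}. We write $d^H$ and $d^V$ for the horizontal and vertical parts of a differential, and measure them with $g_0$ and $g_Y$ respectively.

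\begin{lemma}\label{Lem:extension}
There exist a positive $C^k$ function $f_0$ on $M\times Y$ and Lipschitz functions $U_z$ on $X\times Y$, for $z\in\G$, with the following properties. Along the leaves $f_0\,|c_\omega'|=R$. Uniformly in $z$, we have $U_z=D(z,a)+O(1)$ on $\{ao\}\times Y$, and
\[
|d^HU_z|\le f_0(1+C\rho),\qquad |d^VU_z|^2\le C\rho\qquad\text{almost everywhere}.
\]
\end{lemma}

\begin{proof}
The connection is flat near the curves $c_\omega$. So each point of $\Lambda$ has a chart $(x,y)$, with $x\in M$, in which horizontal means $dy=0$. We may arrange that in this chart $\Lambda$ consists of the points $(c(\tau),y)$ with $y\in\Cc$. Here $c$ is a single embedded arc, $|\tau|\le2$, the set $\Cc\subset y(\Sigma)$ is compact, and $y(\omega)$ lies on the leaf of $\omega$. Let $\tau(x)$ be the parameter of the nearest point projection to $c$. Then $|d\tau|=1/|c'|$ along $c$.

Let $\{\chi_Q\}$ be a Whitney partition of unity on $\R^N\setminus\Cc$, and let $y_Q\in\Cc$ be a point nearest to the cube $Q$. For a function $F(\tau,y)$ on $\Lambda$, put
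\[
EF(x,y):=\sum_Q\chi_Q(y)F(\tau(x),y_Q)\quad(y\notin\Cc),\qquad EF(x,y):=F(\tau(x),y)\quad(y\in\Cc).
\]
Suppose that $|F(\tau,y)-F(\tau,y')|\le C|y-y'|^K$ on $\Cc$. The usual estimates \cite[Chapter VI]{Ste} then give, for $y'\in\Cc$ and $1\le j<K$,
\begin{equation}\label{Eq:Whitney}
|EF(x,y)-F(\tau(x),y')|\le C|y-y'|^K,\qquad |\partial_y^jEF|\le C\dist(y,\Cc)^{K-j}.
\end{equation}
By Lemma \ref{Lem:calibration}(iii) and \eqref{Eq:flat}, this applies to $R$ and its $\tau$-derivatives, so $ER$ is a positive $C^k$ function. It also applies to $u_z$ in every lift of the chart, uniformly. Since $E$ takes convex combinations, Lemma \ref{Lem:calibration}(i) yields
\begin{equation}\label{Eq:horizontal}
|d^HEu_z|\le|d\tau|\,ER .
\end{equation}

Cover $\Lambda$ by finitely many charts, with associated $\tau_i$ and $E_i$ for $i\ge1$. Take a smooth partition of unity $\zeta_0+\sum_{i\ge1}\zeta_i=1$ such that $\zeta_0$ vanishes near $\Lambda$ and $\zeta_i$ is supported in the $i$-th chart. Interpolating the values $D(z,a)$ by a $\G$-invariant partition of unity, we obtain smooth functions $U_z^0$ with uniformly bounded differentials and with $U_z^0=D(z,a)+O(1)$ on $\{ao\}\times Y$. Define
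\[
f_0:=\zeta_0+\sum_{i\ge1}\zeta_i\,|d\tau_i|\,E_iR,\qquad U_z:=\zeta_0U_z^0+\sum_{i\ge1}\zeta_i\,E_iu_z .
\]
By Lemma \ref{Lem:calibration}(ii), the functions glued into $U_z$ differ by $O(1)$. Hence $U_z=U_z^0+O(1)$, and $dU_z$ is uniformly bounded. This gives the required bounds outside any fixed neighborhood of $\Lambda$, because $\rho\ge c$ there.

Now consider a point at small distance $\delta$ from $\Lambda$. There $\zeta_0$ vanishes, and the relevant $\tau_i$ agree up to reindexing. Apply \eqref{Eq:Whitney} with the leaf through a nearest point of $\Lambda$. It shows that the values $E_iu_z$ agree up to $C\delta^K$. Since $\sum_id\zeta_i=0$, the terms in which a derivative falls on $\zeta_i$ add up to $O(\delta^K)$. By \eqref{Eq:horizontal} and \eqref{Eq:Whitney},
\[
|d^HU_z|\le f_0+C\delta^K,\qquad|d^VU_z|\le C\delta^{K-1}.
\]
As $\rho\asymp\delta^{K-1}$, the lemma follows.
\end{proof}

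\begin{proof}[Proof of Proposition \ref{Prop:independent}]
Let $C$ be the constant in Lemma \ref{Lem:extension}. Put $A:=2C+1$ and $f:=f_0(1+A\rho)$. Declare the horizontal and vertical spaces to be orthogonal, and set
\[
g:=f^2g_0\ \oplus\ Bf^{-2(n-2)/N}g_Y,
\]
where the constant $B$ is so large that $Bf^{-2(n-2)/N}\ge A$. Then $\vol_g=B^{N/2}f^2\,\vol_{g_0}\otimes\vol_{g_Y}$, and the $g$-gradient of $\varphi\circ\pi$ is $f^{-2}(\nabla\varphi)^H$. Thus \eqref{Eq:div} gives (i).

Since $0\le\rho\le1$, we have $(1+C\rho)/(1+A\rho)\le1-\rho/2$. Therefore
\[
|dU_z|_g^2\le\Big(\frac{1+C\rho}{1+A\rho}\Big)^2+\frac{C\rho}{A}\le1 .
\]
So $U_a$ is $1$-Lipschitz for $g$, and
\[
d_g(ap,bp)\ge U_a(bp)-U_a(ap)\ge D(a,b)-O(1).
\]
Conversely, since $\G$ is non-elementary, any $a,b\in\G$ lie within a uniformly bounded distance of two points $x_i,x_j$ of a bi-infinite geodesic $\bx$. The leaf of $\bx$ is horizontal and has $g$-speed $R=T'$. Its length between the times $i$ and $j$ is thus $|T(j)-T(i)|$, which equals $D(a,b)+O(1)$ by \eqref{Eq:time}. This proves (ii).
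\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:existence}]
The group $\G$ is finitely presented, so it is the fundamental group of a closed smooth $4$-manifold $M$. Take any smooth metric $g_0$ on $M$, with Green function $G_0$, and apply Proposition \ref{Prop:independent} to $D=D_{g_0}$.

Let $\varphi\ge0$ be smooth and compactly supported on $X$. By (i), the function $w=(G_0\varphi)\circ\pi$ solves $-\Delta_gw=f^{-2}\varphi\circ\pi$. It tends to zero at infinity, so by the maximum principle it is the Green potential of $f^{-2}\varphi\circ\pi$. Hence
\[
G_0(x,x')=B^{N/2}\int_YG\big((x,y),(x',y')\big)\,d\vol_{g_Y}(y').
\]
By the Harnack inequality, $G$ is comparable to $G_0\circ(\pi\times\pi)$ at large distances. Together with (ii), this gives \eqref{Eq:main}.

The heat semigroup contracts $L^1$ and decays exponentially on $L^2$, so it decays exponentially on $L^r$ for $1<r\le2$. Thus $G(x,\cdot)^r$ is integrable at infinity for these $r$, and \eqref{Eq:main} gives $v\le1$. By the parabolic Harnack inequality, $p_t(x,y)\le CG(x,y)$ for $t\ge1$. Since $p_t$ is also bounded, we get $-\log p_t(x,y)\ge d(x,y)-C$, and so $h\ge\ell$. Now $0<\ell\le h\le\ell v\le\ell$, which forces $v=1$ and $h=\ell v$.

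Finally, by (i) the Brownian motion of $g$ projects to a time change of that of $g_0$, so the two have the same harmonic measure. By \eqref{Eq:Martin} and (ii), its Radon-Nikodym cocycle is comparable to $e^{-b}$, where $b$ is the Busemann function of $d_g$. It is therefore a quasi-conformal measure of dimension $v=1$, that is, a Patterson-Sullivan measure.
\end{proof}

\section{Variation of Green lengths}\label{Sec:variation}

From now on $g_0$ is a smooth negatively curved metric on a closed $n$-manifold $M$. We fix the exponents
\[
s:=n+1,\qquad k_0:=n+4,\qquad N:=k_0+2s+6,
\]
so that $H^s\subset C^1$ and $H^{k_0}\subset C^3$. Let $\Vc$ be a $C^3$ ball of smooth metrics about $g_0$, of radius $3\varepsilon_0$. We take it so small that the curvature is uniformly negative on $\Vc$, and that Proposition \ref{Prop:Ancona} and \eqref{Eq:gradient} for $j\le2$ hold uniformly.

Let $\Uc$ be a $C^\infty$ neighborhood of $g_0$ with $C^3$ diameter at most $\varepsilon_0$, on which \eqref{Eq:gradient} holds uniformly for $j\le N+1$. We shall shrink $\Uc$ finitely many times. All constants are uniform in $g\in\Uc$.

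\subsection{Two length spectra}

For a non-trivial conjugacy class $\gamma$, let $L_g(\gamma)$ be the length of the closed $g$-geodesic in that class. The {\it Green length} of $\gamma$ is
\[
L^G_g(\gamma):=\lim_{j\to\infty}\frac1jD_g(1,\gamma^j).
\]
For a function $F$ on conjugacy classes, write $\|F\|:=\sup_\gamma|F(\gamma)|/L_{g_0}(\gamma)$.

Let $g\in\Uc$ and $g'\in\Vc$. For a $g$-unit vector $\xi$ at $x$, with forward endpoint $\xi_+$, put
\[
P_{g'}(\xi):=d_x\log K_{g'}(x,\xi_+)(\xi).
\]
By \eqref{Eq:Martin}, the integral of $P_{g'}$ over the closed $g$-geodesic $\gamma$ is $L^G_{g'}(\gamma)$. The rays of two vectors at distance $\delta$ stay close for a time $c\log(1/\delta)$. So the boundary Harnack estimate behind (A3), together with interior estimates, shows that $P_{g'}$ is H\"older continuous on the unit tangent bundle $S_gM$. Its exponent and norm are uniform.

The harmonic measure of $g$ is the Gibbs class of $-P_g$, a potential of pressure zero. By \cite{Kai90,Led90},
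\begin{equation}\label{Eq:criterion}
h=\ell v\quad\Longleftrightarrow\quad L^G_g=v\,L_g .
\end{equation}

For a symmetric $2$-tensor $u$, let $\widehat u(\xi):=u(\xi,\xi)$ on $S_gM$, and let $Iu(\gamma):=\int_\gamma\widehat u$ be its X-ray transform. We have
\begin{equation}\label{Eq:length}
\big\|L_{g+u}-L_g-\tfrac12Iu\big\|\le C\|u\|_{C^3}^2\qquad\text{if }\|u\|_{C^3}\le\varepsilon_0
\end{equation}
(cf.\ \cite[Proposition 2.1]{GL}). For the upper bound, measure the $g$-geodesic with $g+u$. For the lower bound, note that the $(g+u)$-geodesic has $g$-length at least $L_g(\gamma)$. Its geodesic curvature for $g$ is $O(\|u\|_{C^1})$, so in negative curvature it is $O(\|u\|_{C^1})$-close to the $g$-geodesic in the $C^1$ sense.

\subsection{The first variation is smoothing}

Write $\langle a,b\rangle:=1+|a,b|$.

\begin{lemma}\label{Lem:3G}
Uniformly for metrics in $\Vc$,
\[
\int_Xw_aw_b\le C\langle a,b\rangle\,G[a,b],\qquad
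\iint w_a(x)G(x,y)w_b(y)\,dx\,dy\le C\langle a,b\rangle^2\,G[a,b].
\]
\end{lemma}

\begin{proof}
Fix a geodesic from $a$ to $b$, and let $z_*$ be a point on it nearest to $z\in\G$. By (A2),
\[
G[a,z]\,G[z,b]\le C\,G[a,b]\,G[z_*,z]^2 .
\]
Sum first over the $z$ with a given $z_*$, using \eqref{Eq:Agmon}, and then over $z_*$. This gives
\[
\sum_zG[a,z]\,G[z,b]\,\langle z,b\rangle^j\le C\langle a,b\rangle^{j+1}G[a,b]\qquad(j=0,1).
\]
Now divide $X$ into the translates of a bounded fundamental domain. On the translate by $z$ we have $w_a\asymp G[a,z]$. The integral of $G$ over the product of the translates by $z$ and $z'$ is at most $CG[z,z']$. The case $j=0$ gives the first inequality, and the cases $j=0$ and $j=1$ in succession give the second.
\end{proof}

\begin{proposition}\label{Prop:variation}
For each $g\in\Uc$ there is a linear map $H$, from smooth symmetric $2$-tensors to functions on conjugacy classes, such that
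\begin{itemize}
\item[(i)] $\|L^G_{g+u}-L^G_g-Hu\|\le C\|u\|_{C^3}^{3/2}$ if $\|u\|_{C^3}\le\varepsilon_0$;
\item[(ii)] $\|Hu\|\le C\|u\|_{H^{-N}}$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $\|u\|_{C^3}=\varepsilon_0$ and $g_t:=g+tu$ for $|t|\le1$. Write the Dirichlet form of $g_t$ as $\int_X\kappa_t(dw,dw')\,d\vol_g$. The tensor $\kappa_t$ is $\G$-invariant, and $\dot\kappa_t$ and $\ddot\kappa_t$ are bounded in $C^1$. Moreover $\dot\kappa_0$ is obtained from $u$ by a smooth linear bundle map.

The function $w_a$ for $g_t$ is the solution in $W^{1,2}(X)$ of
\[
\int_X\kappa_t(dw_a,d\varphi)\,d\vol_g=\int\varphi\,d(a\mu)\qquad\text{for all }\varphi\in W^{1,2}(X).
\]
By the spectral gap it depends smoothly on $t$, and differentiation gives
\begin{align*}
\partial_tG[a,b]&=-\int\dot\kappa_t(dw_a,dw_b),\\
\partial_t^2G[a,b]&=-\int\ddot\kappa_t(dw_a,dw_b)+2\iint\dv(\dot\kappa_tdw_a)(x)\,G(x,y)\,\dv(\dot\kappa_tdw_b)(y).
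\end{align*}
By \eqref{Eq:gradient} and Lemma \ref{Lem:3G},
\begin{equation}\label{Eq:second}
|\partial_t^2D_{g_t}(a,b)|\le C\langle a,b\rangle^2 .
\end{equation}

We need a bound which is linear in $|a,b|$. Fix $a\ne b$, put $\Phi(t):=D_{g_t}(a,b)/|a,b|$, and let $l\ge n_0$ be an integer. We claim that $\Phi$ is within $Ce^{-\alpha l}$ of a function whose second derivative is bounded by $Cl$.

If $|a,b|<2l$, this follows from \eqref{Eq:second}. Otherwise choose $a=a_0,\dots,a_J=b$ along a geodesic, with gaps between $l$ and $2l$. By (A3), for $i\le J-2$,
\[
D_{g_t}(a_i,b)-D_{g_t}(a_{i+1},b)=D_{g_t}(a_i,a_{i+2})-D_{g_t}(a_{i+1},a_{i+2})+O(e^{-\alpha l}).
\]
Summing over $i$ writes $D_{g_t}(a,b)$, up to $O(Je^{-\alpha l})$, as a sum of at most $2J$ terms. Each has second derivative $O(l^2)$ by \eqref{Eq:second}. Since $Jl\le|a,b|$, the claim follows.

Choosing $l$ of order $\log(1/t)$, we obtain
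\[
|\Phi(2t)-2\Phi(t)+\Phi(0)|\le C(lt^2+e^{-\alpha l})\le Ct^{3/2}\qquad(0<t\le\tfrac12).
\]
Divide by $2t$ and sum over dyadic scales. This yields
\begin{equation}\label{Eq:Taylor}
|\Phi(t)-\Phi(0)-t\Phi'(0)|\le Ct^{3/2}\qquad(0<t\le1),
\end{equation}
uniformly in $a$ and $b$. Take $a=1$ and $b=\gamma^j$, and note that $\lim_j|1,\gamma^j|/j\asymp L_{g_0}(\gamma)$. For each $t$ the quantity $D_{g_t}(1,\gamma^j)/j$ converges. So \eqref{Eq:Taylor} shows that
\[
Hu(\gamma):=\lim_{j\to\infty}\frac1j\,\partial_tD_{g+tu}(1,\gamma^j)\Big|_{t=0}
\]
exists. It is linear in $u$, and (i) follows from \eqref{Eq:Taylor}.

For (ii), observe that $\partial_tD_{g_t}(a,b)|_{t=0}$ is the pairing on $M$ of $\dot\kappa_0$ with the tensor
\[
\frac1{G[a,b]}\sum_{z\in\G}z^*(dw_a\otimes dw_b).
\]
By \eqref{Eq:gradient} and Lemma \ref{Lem:3G}, the $C^N$ norm of this tensor is at most $C\langle a,b\rangle$. The pairing is therefore at most $C\langle a,b\rangle\|u\|_{H^{-N}}$.
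\end{proof}

\section{Maximal dimension in negative curvature}\label{Sec:finite}

\subsection{Thermodynamic formalism}

Fix a Markov coding of the geodesic flow of $g_0$ by a suspension over an irreducible subshift of finite type, which we now denote by $\Sigma$ \cite{Bow}. By structural stability (see \cite{KKPW}), after shrinking $\Uc$, it gives a coding over the same $\Sigma$ for every $g\in\Uc$. The coding maps and the roof functions $r$ are uniformly H\"older, and $r\asymp1$.

For a function $\varphi$ on $S_gM$, let $\overline\varphi$ be the function on $\Sigma$ obtained by integrating $\varphi$ under the roof. We can choose one exponent $\theta>0$ such that
\[
\|\overline\varphi\|_\theta\le C\|\varphi\|_{C^1},\qquad\|\overline{P_{g'}}\|_\theta\le C\quad(g'\in\Vc),\qquad\|\overline{J}\|_\theta\le C .
\]
Here $\|\cdot\|_\theta$ is the norm of $C^\theta(\Sigma)$, and $J$ is the infinitesimal unstable Jacobian of $g$. The Liouville measure corresponds to the equilibrium state $m_0$ of $-\overline J$ \cite{BR}.

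Let $\mathcal B$ be the second derivative of the pressure at $-\overline J$. For H\"older functions $\varphi,\psi$ on $S_gM$ of Liouville mean zero, the asymptotic covariance under the geodesic flow is \cite{PP}
\begin{equation}\label{Eq:cov}
\Cov_g(\varphi,\psi)=\mathcal B(\overline\varphi,\overline\psi)\Big/\int r\,dm_0 .
\end{equation}

For a function $F$ on the periodic orbits of $\Sigma$, let $[F]$ be the supremum of $|F|$ divided by the period. A function on $\Sigma$ defines such an $F$ through its Birkhoff sums. So does a function on conjugacy classes, and then $[F]\le C\|F\|$.

We say that $F$ is {\it tame with constant $A$} if for every $\delta\in(0,1]$ there exists $\varphi_\delta\in C^\theta(\Sigma)$ with
\[
[F-\varphi_\delta]\le A\delta,\qquad\|\varphi_\delta\|_\theta\le A\delta^{-2}.
\]
The tame functions form a vector space which contains $C^\theta(\Sigma)$.

\begin{lemma}\label{Lem:tame}
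For $\psi\in C^\theta(\Sigma)$, the functional $\mathcal B(\cdot,\psi)$ extends linearly to the tame functions. If $F$ is tame with constant $A$, then
\[
|\mathcal B(F,\psi)|\le C\|\psi\|_\theta\,[F]^{1/2}A^{1/2}.
\]
\end{lemma}

\begin{proof}
Assume that $\|\psi\|_\theta\le1$, and let $m_t$ be the equilibrium state of $-\overline J+t\psi$ for $|t|\le1$. These potentials lie in a fixed compact subset of $C^{\theta/2}(\Sigma)$, and the pressure is real analytic on that space \cite{PP}. Hence, for $\varphi\in C^\theta(\Sigma)$, the sixth derivative of $t\mapsto\int\varphi\,dm_t$ is bounded by $C\|\varphi\|_\theta$. The function itself is bounded by $[\varphi]$, because periodic measures are dense. Its derivative at $0$ is $\mathcal B(\varphi,\psi)$, so the Landau-Kolmogorov inequality gives
\begin{equation}\label{Eq:LK}
|\mathcal B(\varphi,\psi)|\le C[\varphi]^{5/6}\|\varphi\|_\theta^{1/6}.
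\end{equation}

Let $F$ be tame with constant $A$. For $\delta/2\le\delta'\le\delta$, inequality \eqref{Eq:LK} gives
\[
|\mathcal B(\varphi_\delta-\varphi_{\delta'},\psi)|\le CA\delta^{1/2}.
\]
So $\mathcal B(\varphi_\delta,\psi)$ has a limit $\mathcal B(F,\psi)$ as $\delta\to0$, and it is within $CA\delta^{1/2}$ of that limit. The same estimate shows that the limit does not depend on the approximants. It is therefore linear in $F$.

We have $[F]\le2A$. For any $\delta\in(0,1]$ with $\delta\ge[F]/(2A)$, we have $[\varphi_\delta]\le3A\delta$. Then \eqref{Eq:LK} gives $|\mathcal B(F,\psi)|\le CA\delta^{1/2}$. It remains to let $\delta$ decrease to $[F]/(2A)$.
\end{proof}

\begin{lemma}\label{Lem:compact}
For smooth $u$, the function $Hu$ is tame with constant $C\|u\|_{C^3}$, and
\[
|\mathcal B(Hu,\psi)|\le C\|\psi\|_\theta\,\|u\|_{H^{-s-2}} .
\]
\end{lemma}

\begin{proof}
For the first claim we may assume that $\|u\|_{C^3}=\varepsilon_0$. Take
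\[
\varphi_\delta:=\delta^{-2}\big(\overline{P_{g+\delta^2u}}-\overline{P_g}\big).
\]
Then $\|\varphi_\delta\|_\theta\le C\delta^{-2}$, and Proposition \ref{Prop:variation}(i) gives $[Hu-\varphi_\delta]\le C\delta$.

By Lemma \ref{Lem:tame} and Proposition \ref{Prop:variation}(ii), every smooth $u$ satisfies
\[
|\mathcal B(Hu,\psi)|\le C\|\psi\|_\theta\,\|u\|_{H^{-N}}^{1/2}\|u\|_{H^{k_0}}^{1/2}.
\]
Decompose $u=\sum_{j\ge0}u_j$, where $u_j$ is the spectral projection of $u$ for $(1+\nabla^*\nabla)^{1/2}$ to $[2^j,2^{j+1})$. The series converges in $H^{k_0}$, so we may estimate term by term. Since $(N-k_0)/2=s+3$, the $j$-th term is at most
\[
C\|\psi\|_\theta\,2^{-j(s+3)}\|u_j\|_{L^2}\le C\|\psi\|_\theta\,2^{-j}\|u\|_{H^{-s-2}} .
\]
Summing over $j$ proves the lemma.
\end{proof}

\subsection{The normal operator}

The normal operator $\Pi^g$ acts on symmetric $2$-tensors. Up to a positive normalizing constant, it is defined by
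\[
\langle\Pi^gu,w\rangle_{L^2(g)}=\Cov_g\big(\widehat u-a_u,\widehat w-a_w\big)+a_ua_w,
\]
where $a_u$ is the Liouville mean of $\widehat u$. We use two known facts about it.

First, $\Pi^{g_0}$ is a pseudodifferential operator of order $-1$ which is elliptic on divergence-free tensors \cite{Gui,GL}. Second, $g\mapsto\Pi^g$ is continuous from the $C^\infty$ topology to the pseudodifferential operators of order $-1$ \cite[Section 4]{GKL}. In particular it is continuous in the operator norm from $H^{-s-1}$ to $H^{-s}$. After shrinking $\Uc$, we therefore have
\begin{equation}\label{Eq:elliptic}
\|u\|_{H^{-s-1}}\le C\big(\|\Pi^gu\|_{H^{-s}}+\|u\|_{H^{-s-2}}\big)\qquad\text{if }g\in\Uc\text{ and }\dv_{g_0}u=0 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{Thm:finite}]
Let $g,g'\in\Ec\cap\Sc(g_0)\cap\Uc$, and put $u:=g'-g$. By \eqref{Eq:criterion},
\[
L_{g+u}-L_g=L^G_{g+u}-L^G_g .
\]
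So \eqref{Eq:length} and Proposition \ref{Prop:variation}(i) show that $F:=\frac12Iu-Hu$ satisfies $[F]\le C\|u\|_{C^3}^{3/2}$. The function $Iu$ is given by the Birkhoff sums of $\overline{\widehat u}$. Hence, by Lemma \ref{Lem:compact}, $F$ is tame with constant $C\|u\|_{C^3}$. Apply Lemma \ref{Lem:tame} to $F$ and Lemma \ref{Lem:compact} to $Hu$. We obtain
\[
|\mathcal B(\overline{\widehat u},\psi)|\le C\|\psi\|_\theta\big(\|u\|_{H^{-s-2}}+\|u\|_{C^3}^{5/4}\big).
\]

Take $\psi=\overline{\widehat w}-a_wr$, where $\|w\|_{H^s}\le1$; then $\|\psi\|_\theta\le C$. The mean $a_u$ is a multiple of the integral of the $g$-trace of $u$, so $|a_u|\le C\|u\|_{H^{-s-2}}$. Also $|\mathcal B(r,\psi)|\le C$. By \eqref{Eq:cov} and duality,
\[
\|\Pi^gu\|_{H^{-s}}\le C\big(\|u\|_{H^{-s-2}}+\|u\|_{C^3}^{5/4}\big).
\]

Put $k_1:=5k_0+4(s+1)$. Interpolation between Sobolev spaces gives
\[
\|u\|_{C^3}^{5/4}\le C\|u\|_{H^{k_0}}^{5/4}\le C\|u\|_{H^{-s-1}}\|u\|_{H^{k_1}}^{1/4}.
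\]
Shrink $\Uc$ so that its diameter in $H^{k_1}$ is small. This term is then absorbed by the left-hand side of \eqref{Eq:elliptic}, and we are left with
\[
\|u\|_{H^{-s-1}}\le C_0\|u\|_{H^{-s-2}} .
\]

Define the Sobolev norms by the operator $(1+\nabla^*\nabla)^{1/2}$ of $g_0$. Let $e_1,\dots,e_m$ be an orthonormal basis for the sum of its eigenspaces with eigenvalue at most $2C_0$. Then
\[
\|u\|_{H^{-s-2}}\le\sum_{i=1}^m|\langle u,e_i\rangle_{L^2}|+\frac1{2C_0}\|u\|_{H^{-s-1}} .
\]
Since $s+1=n+2$, the last two inequalities prove the theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor:finite}]
The growth rate $v(g)$ is continuous in $g$. For each $\gamma$, so are $L_g(\gamma)$ and $L^G_g(\gamma)$, by \eqref{Eq:length} and Proposition \ref{Prop:variation}. By \eqref{Eq:criterion}, the condition $h=\ell v$ is closed.

Let $g_0$ satisfy $h=\ell v$, and rescale it so that $g_0\in\Ec$. Take $m$ from Theorem \ref{Thm:finite}. The set $\Ec\cap\Sc(g_0)\cap\Uc$ injects continuously into $\R^m$. By invariance of domain, it contains no continuous injective image of an open ball of $\R^{m+1}$.

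A family as in the statement would produce such an image, after we normalize by $g\mapsto v(g)^2g$ and move to the slice. So no such family exists.

Finally, suppose that $h=\ell v$ on a neighborhood of $g_0$. Choose an $(m+1)$-dimensional space of divergence-free tensors which does not contain $g_0$. On a small ball in this space, the map $u\mapsto v(g_0+u)^2(g_0+u)$ is continuous and injective, with values in $\Ec\cap\Sc(g_0)\cap\Uc$. This is again impossible. Hence the condition $h=\ell v$ has empty interior.
\end{proof}

\end{document}
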